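\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\LL}{\mathbb L}
\newcommand{\PP}{\mathbb P}
\newcommand{\Fl}{\mathbb F\ell}
\newcommand{\Gr}{\mathit{Gr}}
\newcommand{\calC}{\mathcal C}
\newcommand{\calD}{\mathcal D}
\newcommand{\calF}{\mathcal F}
\newcommand{\calK}{\mathcal K}
\newcommand{\calL}{\mathcal L}
\newcommand{\calR}{\mathcal R}
\newcommand{\pp}{\mathfrak p}
\newcommand{\tY}{\widetilde Y}
\newcommand{\Zs}{Z^{\rm sub}}
\newcommand{\Zq}{Z^{\rm quo}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Coh}{Coh}
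\DeclareMathOperator{\im}{im}

\begin{document}

\title[Schubert Galois groups in two-step flag manifolds]{The structure of Schubert Galois groups\\ in two-step flag manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every Schubert problem in a two-step flag manifold $\Fl(k_1,k_2;n)$ is a tower of fibrations. Each layer of its Galois group is a direct product of symmetric groups acting on ordered set partitions. Consequently, its composition factors are alternating or have order 2 or 3. The primitive Galois groups are exactly the symmetric groups acting primitively on subsets of a fixed size, and a 2-transitive Galois group is full symmetric. The Galois groups over $\QQ$ and over $\CC$ coincide.
\end{abstract}

\maketitle

\section*{Introduction}

Since Jordan~\cite{J} and Harris~\cite{Ha}, the Galois group of an enumerative problem has served to measure the structure carried by its solutions. In the Schubert calculus this group is usually large. Vakil~\cite{Va} gave a recursive test for it to contain the alternating group, and the test was used to treat all of $\Gr(2,n)$~\cite{BdCS}. Sottile and White proved 2-transitivity in $\Gr(3,n)$~\cite{SW}. More recently, Liao and Rybnikov obtained lower bounds from the action of the cactus group on tableaux~\cite{LR}.

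There are also \emph{enriched} problems, whose group is not full symmetric. Derksen and Vakil found problems in Grassmannians with group $S_m$ acting on the $k$-subsets of $[m]:=\{1,\dotsc,m\}$~\cite[Section~3.14]{Va}. A problem in $\Fl(2,4;6)$ has group $S_3$ acting regularly on six solutions~\cite[Theorem~2.18]{RSSS}. Mart\'in del Campo, Sottile, and Williams~\cite{MSW} examined every problem in $\Gr(4,9)$ and found that all 149 essential enriched problems are fibrations. Many of these belong to infinite families~\cite{SWY}. The authors of~\cite{MSW} proposed a general classification, observed that no known Schubert Galois group is 2-transitive without being full symmetric, and conjectured that the groups over $\QQ$ and $\CC$ agree. The survey~\cite{SY} discusses this inverse Galois problem.

We determine the structure of all Schubert Galois groups in the manifold $\Fl(k_1,k_2;n)$ of pairs of nested subspaces of $\CC^n$. We allow $k_1=k_2$, so Grassmannians are included. So are the three-point Gromov--Witten problems in Grassmannians, by~\cite{BKT}.

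\begin{theorem}\label{T:main}
Let $\Omega\neq\emptyset$ be the set of solutions of a Schubert problem in $\Fl(k_1,k_2;n)$ and let $G$ be its Galois group over $\CC$. There are $G$-equivariant surjections
\[
 \Omega=\Omega_1\ \longrightarrow\ \Omega_2\ \longrightarrow\ \dotsb\ \longrightarrow\ \Omega_{r+1}=\{\mathrm{pt}\}
\]
with the following properties, where $G_j$ is the group that $G$ induces on $\Omega_j$.
\begin{enumerate}
\item The kernel of $G_j\to G_{j+1}$ is a direct product $S_{m_1}\times\dotsb\times S_{m_t}$.
\item Each fiber of $\Omega_j\to\Omega_{j+1}$ is one orbit of this kernel. It is a product of $t$ sets, the $i$th being the set of ordered partitions of $[m_i]$ into parts of prescribed sizes.
\end{enumerate}
The Galois group over $\QQ$ is also $G$.
\end{theorem}

\begin{corollary}\label{C:main}
Every composition factor of $G$ is an alternating group or has order $2$ or $3$. If $G$ is primitive, then it is $S_m$ acting on the $k$-subsets of $[m]$, for some $k$ and $m$. If $G$ is $2$-transitive, then it is the full symmetric group on $\Omega$.
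\end{corollary}

The examples of Derksen and Vakil realize all of these composition factors and all of these primitive groups.

The proof uses neither a Littlewood--Richardson rule nor the classification of finite simple groups. Its main tool is a determinant $J(z,z')$ that depends on two solved instances of the problem. It restricts to the Jacobian when $z=z'$, and it vanishes when $z$ and $z'$ are different solutions of one instance. For Grassmannians this is the pairing studied by Belkale~\cite{Be} and by Derksen, Schofield, and Weyman~\cite{DSW}. We also borrow the study of pairs of solutions by relative position from~\cite{SW}. The description of conormal vectors as nilpotent Higgs fields, stratified by Jordan type, comes from the theory of the global nilpotent cone~\cite{La,Bo}.

Section~\ref{S:back} restates Schubert problems in terms of sheaves and defines $J$. Section~\ref{S:ram} describes how solutions collide over a branch divisor. In Section~\ref{S:fib} we deduce that the problem is a tower whose fibers are orbits of real reflection groups. Section~\ref{S:sym} shows that these groups have type $A$ and completes the proof.

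\section{Background}\label{S:back}

\subsection{Schubert problems as flags of sheaves}
Fix a Schubert problem in $\Fl(k_1,k_2;n)$ with $s$ conditions and at least one solution. Let $Y:=(\Fl_n)^s$ be its space of instances. Let $X$ be a weighted projective line with $s$ rational points of weight $n$. We use the following facts from~\cite{GL}. A vector bundle on $X$ is a vector bundle on $\PP^1$ with a filtration of length $n$ in each marked fiber. For coherent sheaves on $X$ we have $\Ext^2=0$. The twist $\tau$ by the dualizing sheaf is an autoequivalence, and
\begin{equation}\label{E:Serre}
 \Ext^1(A,B)^*=\Hom(B,\tau A),\qquad \chi(B,\tau A)=-\chi(A,B).
\end{equation}
Here $\chi=\dim\Hom-\dim\Ext^1$ depends only on classes in the Grothendieck group.

The stack $\Coh_\alpha$ of sheaves of class $\alpha$ is smooth of dimension $-\chi(\alpha,\alpha)$. It is irreducible and unirational. Indeed, after a twist, any two sheaves of class $\alpha$ are cokernels of injections between the same two sums of summands of the canonical tilting bundle, and these injections form a smooth chart. We usually omit the class from the notation.

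A point of $Y$ is a sheaf $M$ whose underlying bundle is $\mathcal O^n$, and $Y\to\Coh$ is a $GL_n$-torsor over an open substack. We pull back to $Y$ every stack that parametrizes $M$ with additional structure. A subspace of $\CC^n$, with its induced filtrations, is a subsheaf of $M$ whose class records its dimension and Schubert positions. Conversely, a subsheaf of that class has underlying degree zero, so it comes from a subspace in positions at least as special. The Schubert problem is therefore the projective morphism
\[
 \pi\colon Z\longrightarrow Y,\qquad Z=\{\,0=F_0\subset F_1\subset F_2\subset F_3=M\,\},
\]
where the classes of the $F_i$ are prescribed. By the next subsection, $Z$ is smooth and irreducible. It is birational to the usual incidence variety, so it is rational and $\pi$ is generically finite.

\subsection{Sheaves with two filtrations}\label{SS:lattice}
Two chains $A_\bullet,A'_\bullet$ of subsheaves of $M$ generate a distributive lattice. Its \emph{pieces}
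\[
 M_{ij}=(A_i\cap A'_j)/(A_{i-1}\cap A'_j+A_i\cap A'_{j-1})
\]
are partially ordered by the product order on indices. Let $Z_\Pi$ parametrize such lattices with pieces of prescribed classes. Such an object is built by adding the pieces one at a time, from the bottom or from the top, each by an extension. As $\Ext^2=0$, each step is a vector bundle stack over the product of the previous stage with $\Coh$; compare~\cite[Section~3]{GHS}. Thus $Z_\Pi$ is smooth, irreducible, and unirational, and the map recording the pieces is smooth.

Choose injective resolutions of the pieces and assemble them by the horseshoe lemma. For two such sheaves, $\RHom(M,M')$ is then a complex with one block $\RHom(M_p,M'_q)$ for each \emph{edge} $p\to q$. A set of edges spans a subcomplex if it is closed under raising the source and lowering the target. All resulting subquotient complexes have cohomology in degrees 0 and 1, so on them $H^0$ is left exact and $H^1$ is right exact.

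For $M'=M$, the edges $p\to q$ with $q\le p$ span a subcomplex $\pp_\Pi$, and $H^1(\pp_\Pi)$ is the space of first-order deformations. If $\Pi'$ is a coarser lattice, then $Z_\Pi\to Z_{\Pi'}$ has relative tangent complex $\pp_{\Pi'}/\pp_\Pi$. Its relative dimension is the Euler characteristic of this complex, and the cokernel of its differential is $H^1$.

\subsection{The Bezoutian}
For flags $z=(M,F_\bullet)$ and $z'=(M',F'_\bullet)$ in $Z$, let $\calK(z,z')$ be the quotient complex with edges $F_i/F_{i-1}\to F'_j/F'_{j-1}$ for $i<j$. An element $\varphi$ of $H^0(\calK)$ is a pair of maps $\varphi_i\colon F_i\to M'/F'_i$, $i=1,2$, inducing the same map $F_1\to M'/F'_2$. By~\eqref{E:Serre},
\begin{equation}\label{E:H1}
 H^1(\calK)^*=\{\xi\colon M'\to\tau M\mid \xi(F'_i)\subset\tau F_{i-1}\text{ for }i=1,2,3\}.
\end{equation}
The complex $\calK(z,z)$ is the relative tangent complex of $\pi$, so $\chi(\calK)=0$. Its determinant $J(z,z')$ is a section of a line bundle on $Z\times Z$, and $J(z,z)$ is the Jacobian of $\pi$. If $z\neq z'$ and $\pi(z)=\pi(z')$, then the identity of $M$ gives a nonzero element of $H^0(\calK)$, so $J(z,z')=0$.

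Let $\Zs$ and $\Zq$ be the stacks of pairs $F_1\subset F_2$ and $F_2/F_1\subset M/F_1$. The complex $\calK$ is pulled back from $\Zs\times\Zq$. Call a component of $\{J=0\}$ a \emph{prime} if it dominates both factors of $Z\times Z$. Every other component is pulled back from one factor.

\begin{lemma}\label{L:primes}
Every prime is unirational and is defined over $\QQ$.
\end{lemma}

\begin{proof}
At the generic point of a prime $H$, choose $\xi\ne0$ in~\eqref{E:H1} and write $\tau I$ for its image. The sheaf $I$ has the flag $\tau^{-1}\xi(F'_2)\subset I\cap F_1\subset I$. This gives a second chain in $M$ and, by taking preimages, in $M'$. Consider all triples $(z,z',\xi)$ for which the resulting pieces have the same classes. They are built from the flagged sheaf $I$ by adding pieces on top to form $M$ and underneath to form $M'$. As in Section~\ref{SS:lattice}, they form an irreducible unirational family defined over $\QQ$. Its image lies in $\{J=0\}$ and contains the generic point of $H$, so the closure of this image is $H$.
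\end{proof}

\section{Ramification of two-step Schubert problems}\label{S:ram}

Let $D\subset Y$ be an irreducible branch divisor and let $M\in D$ be very general. The fiber $\pi^{-1}(M)$ is finite. Let $\xi\colon M\to\tau M$ span the conormal line to $D$. At a ramified point $z=(M,F_\bullet)$, the map $\pi$ has the local form $(x,u)\mapsto(x^e,u)$ with $e\geq2$. Write $R$ for the divisor of $Z$ with local equation $x=0$, and write $\calK:=\calK(z,z)$. Then $H^1(\calK)^*=\CC\xi$ and $H^0(\calK)=\CC\varphi$ for some $\varphi\neq0$.

Define covectors at $z$ by $\theta(\delta)=\langle\xi,\varphi\delta\rangle$ and $\theta'(\delta)=\langle\xi,\delta\varphi\rangle$, where the products are taken on cochains. The formula for the derivative of a determinant at a matrix of corank one gives, up to a nonzero scalar,
\[
 dJ_{(z,z)}(\delta,\delta')=\theta(\delta)-\theta'(\delta').
\]
The deformations of $z$ are spanned by the images of three Ext groups. Under~\eqref{E:Serre} the restrictions of $\theta$ and $\theta'$ to them are as follows.
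\begin{equation}\label{E:table}
\begin{array}{c|ccc}
 &\Ext^1(M,F_1)&\Ext^1(M/F_1,F_2)&\Ext^1(M/F_2,M)\\\hline
 \theta&\xi\varphi_1&\xi\varphi_2&0\\
 \theta'&0&\varphi_1\xi&\varphi_2\xi
\end{array}
\end{equation}

\begin{proposition}\label{P:simple}
We have $e=2$. The covectors $\theta,\theta'$ are linearly independent and are exchanged by $x\mapsto-x$. The divisor $R$ dominates $\Zs$ or $\Zq$.
\end{proposition}

We prove this after a lemma on deformations of $z$.

\subsection{The Jordan lattice}
By~\eqref{E:H1}, $\xi^3=0$. Set $V_i:=\ker\xi^i$ and $I_i:=\tau^{-i}\im\xi^i$. The chains $I_2\subset V_1\subset V_2$ and $I_1$ generate a lattice with pieces
\[
 B=I_2,\quad P=\frac{I_1\cap V_1}{I_2},\quad C=\frac{I_1}{I_1\cap V_1},\quad N=\frac{V_1}{I_1\cap V_1},\quad Q=\frac{V_2}{I_1+V_1},\quad T=\frac M{V_2}.
\]
The isomorphism $\xi\colon M/V_1\to\tau I_1$ identifies $C,Q,T$ with $\tau B,\tau P,\tau C$. Let $Z_0$ parametrize lattices with these classes. The chains $I_2\subset F_1\subset V_1\subset V_2$ and $I_1\subset F_2$ refine this lattice. Here are the new pieces, which increase upward and to the right. The subscript on a piece is the step of $F_\bullet$ in which it lies.
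\[
\begin{array}{c|ccc}
 M&&&T\\
 V_2&C&Q_2&Q_3\\
 V_1&P_2&N_2&N_3\\
 F_1&P_1&N_1&\\
 I_2&B&&\\\hline
 &I_1&F_2&M
\end{array}
\]
Let $Z_1$ parametrize these refined lattices. The relative tangent complex of $Z_1\to Z_0$ is the subcomplex $\calK^+\subset\calK$ with edges
\[
 P_1\to P_2,\qquad N_i\to N_j\ \ (i<j),\qquad Q_2\to Q_3,\qquad N_1\to P_2,\qquad Q_2\to N_3.
\]
Since $\xi F_2\subset\tau F_1$, we have $\tau^{-1}Q_2\subset P_1$. Let $E$ be the quotient. Then $Q_3$ is an extension of $\tau P_2$ by $\tau E$.

\begin{lemma}\label{L:acyclic}
The complexes $\calK^+$ and $\RHom(Q_2,\tau P_2)$ are acyclic, and $\chi(E,N_2)=0$.
\end{lemma}

\begin{proof}
Let $\calF,\calF_1,\calF_2,\calF_*$ be the stacks of flags whose successive quotients have the classes of
\[
 (C,Q,T),\quad (C,Q_2,Q_3,T),\quad (C,\tau P_1,\tau P_2,T),\quad (C,Q_2,\tau E,\tau P_2,T),
\]
respectively. The assignments $f(M)=M/V_1$ and $g(M)=\tau I_1$ give maps $Z_0\to\calF\times\calF$ and $Z_1\to\calF_1\times\calF_2$. Set
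\[
 \calC_0:=Z_0\times_{\calF\times\calF}\calF,\qquad \calC_1:=Z_1\times_{\calF_1\times\calF_2}\calF_*.
\]
Thus $\calC_0$ parametrizes pairs $(M,\xi)$ of our Jordan type, and $\calC_1$ adds a flag that is lowered by $\xi$ and is in the given position.

On either $Z_0$ or $Z_1$ there are two useful kinds of deformation.
\begin{enumerate}
\item[(a)] Edges with source in $Q$ or $T$ leave $g(M)$ fixed. They give every deformation of $f(M)$ that fixes its bottom piece.
\item[(b)] Edges with target in $B$ or $P$ leave $f(M)$ fixed. They give every deformation of $g(M)$ that fixes its top piece.
\end{enumerate}
The bottom and top pieces deform independently in $\calF$ and in $\calF_*$. Hence both fiber products are transverse, and $\calC_0$ and $\calC_1$ are smooth of the expected dimensions.

The relative tangent complex of $Z_0\to Y$ has sixteen edges. By~\eqref{E:Serre}, the Euler characteristics of the two edges cancel in each of the paths
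\[
 B\to P\to C,\quad C\to Q\to T,\quad B\to N\to C,\quad P\to N\to Q,\quad C\to N\to T.
\]
The other six edges go from $B$ to $C,Q,T$, from $P$ to $Q,T$, and from $C$ to $T$. They contribute $\dim\calF$. Thus $\dim\calC_0=\dim Z_0-\dim\calF=\dim Y$. Also,
\begin{equation}\label{E:dim}
\begin{split}
 \dim\calC_1-\dim\calC_0&=\chi(\calK^+)+\dim\calF_*-\dim\calF_1-\dim\calF_2+\dim\calF\\
 &=\chi(\calK^+)-\chi(Q_2,\tau P_2).
\end{split}
\end{equation}
The conormal variety of $D$ has dimension $\dim Y$ and a dense open subset of it lies in $\calC_0$. So $(M,\xi)$ is a general point of a component of $\calC_0$. By generic smoothness, $\calC_1\to\calC_0$ is smooth at our point.

By (a) and (b), every first-order deformation of $Q$ lifts to $\calC_0$, hence to $\calC_1$, and so it preserves $Q_2$. Therefore $\Ext^1(Q_2,Q_3)=0$. It follows that $\Ext^1(Q_2,\tau P_2)=0$ and that $\calF_1\to\calF$ is smooth at our point.

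Suppose that a covector on $Z_0$ vanishes on the tangent space of $Z_1$. It then vanishes on that of $\calC_0$, so it equals $(df-dg)^*\nu$ for a covector $\nu$ on $\calF$. By (a) on $Z_1$ and the smoothness of $\calF_1\to\calF$, the covector $\nu$ kills every deformation that fixes the bottom piece. By (b), it also kills deformations that move the bottom piece arbitrarily. Thus $\nu=0$, and $Z_1\to Z_0$ is smooth at our point.

The fibers of $Z_1\to Z_0$ and $\calC_1\to\calC_0$ through our point inject into $\pi^{-1}(M)$, so both maps are \'etale there. Hence $\calK^+$ is acyclic, and~\eqref{E:dim} gives $\chi(Q_2,\tau P_2)=0$. This proves the first two assertions.

For the last, keep $(M,\xi)$ fixed. Vary $F_2$ between $I_1$ and $V_2$, keeping the class of $F_2\cap V_1$ fixed. Then vary $F_1$ between $\tau^{-1}\xi F_2$ and $F_2\cap V_1$. Each step is a base change of a map of smooth stacks, so this family of solutions has dimension at least
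\begin{multline*}
 \chi(N_1{+}N_2,N_3)+\chi(Q_2,N_3{+}Q_3)+\chi(E{+}N_1,P_2{+}N_2)\\
 =\chi(\calK^+)-\chi(Q_2,\tau P_2)+\chi(E,N_2)=\chi(E,N_2).
\end{multline*}
Alternatively, vary $F_1$ between $I_2$ and $V_1$, keeping the class of $F_1\cap I_1$ fixed, and then vary $F_2$ between $F_1+I_1$ and $\xi^{-1}\tau F_1$. The same count gives dimension at least $\chi(N_2,\tau E)=-\chi(E,N_2)$. Since $\pi^{-1}(M)$ is finite, $\chi(E,N_2)=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:simple}]
The Jacobian $J(z,z)$ is a unit times $x^{e-1}$. If $e\geq3$, then $\theta=\theta'$. If $e=2$, then $\theta-\theta'$ is a nonzero multiple of $dx$, and $J$ vanishes on the graph of $x\mapsto -x$. In that case $\theta(\partial_x)=-\theta'(\partial_x)\neq0$, so $x\mapsto-x$ exchanges $\theta$ and $\theta'$. In both cases, $\theta=0$ if and only if $\theta'=0$.

We claim that $\xi\varphi_1\ne0$ or $\varphi_2\xi\neq0$. Otherwise $\varphi_1$ maps into $V_1/F_1$ and $\varphi_2$ kills $I_1$. Then $\varphi$ comes from the subcomplex of $\calK$ that omits the edges from $F_1$ to $M/V_1$ and from $I_1$ to $M/F_2$. Modulo the acyclic complex $\calK^+$, this subcomplex is a direct sum $\calL\oplus\calR$, with edges
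\[
 \calL\colon\ B\to P_2,\ B\to N_2,\ P_1\to N_2;\qquad \calR\colon\ N_2\to Q_3,\ N_2\to T,\ Q_2\to T.
\]
Thus $\dim H^0(\calL)+\dim H^0(\calR)=1$. We have inclusions $\Hom(E,N_2)\subset H^0(\calL)$ and $\Hom(N_2,\tau E)\subset H^0(\calR)$. These Hom spaces have equal dimensions by~\eqref{E:Serre} and Lemma~\ref{L:acyclic}, so both are zero.

Suppose that $\varphi$ involves only edges of $\calK^+$ and $\calL$. Then $\xi\varphi_2$ factors through a map $Q_2\to\tau P_2$, which is zero by Lemma~\ref{L:acyclic}. By~\eqref{E:table}, $\theta=0$. Hence $\theta'=0$, and $\varphi_1$ kills $\tau^{-1}\xi F_2$. The class of $\varphi$ in $H^0(\calL)$ therefore lies in $\Hom(E,N_2)=0$, a contradiction.

Suppose instead that $\varphi$ involves only edges of $\calK^+$ and $\calR$. Then $\varphi_1\xi$ factors through a map $Q_2\to\tau P_2$, so $\theta'=0$. Hence $\xi\varphi_2=0$, and the class of $\varphi$ lies in $\Hom(N_2,\tau E)=0$. This proves the claim.

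By the claim and~\eqref{E:table}, $\theta$ and $\theta'$ are nonzero and not proportional, so $e=2$. If $\varphi_2\xi\ne0$, then the conormal vector $\theta-\theta'$ of $R$ is nonzero on $\Ext^1(M/F_2,M)$. These deformations are tangent to the fibers of the smooth map $Z\to\Zs$, so $R\to\Zs$ is smooth at $z$. In the same way, if $\xi\varphi_1\neq0$, then $R\to\Zq$ is smooth at $z$.
\end{proof}

\subsection{Two ramified solutions}
Let $z_1=(M,F_\bullet)$ and $z_2=(M,F'_\bullet)$ be ramified, possibly equal. Near $(z_1,z_2)$, the fiber product $Z\times_YZ$ has equation $x_1^2=x_2^2$. Each of its two branches is the graph of an isomorphism of germs $(Z,z_1)\to(Z,z_2)$. The \emph{relative position} of two flags in one sheaf is the list of classes of the $F_i\cap F'_j$.

\begin{proposition}\label{P:pair}
The relative position is constant on exactly one of the two branches. The corresponding isomorphism, applied in both variables, identifies the germs of $\{J=0\}$ at $(z_1,z_1)$ and $(z_2,z_2)$.
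\end{proposition}

\begin{proof}
Let $Z_w\subset Z\times_YZ$ be the locally closed subscheme of pairs with the relative position of $(z_1,z_2)$. It is smooth, and it contains the germ $x_1=x_2=0$ because $M$ is very general in $D$. So its germ is either this locus or exactly one branch.

Suppose that it is the locus $x_1=x_2=0$. Then the covectors $\theta,\theta'$ of $z_1$ restrict to the same covector on $Z_w$, namely
\[
 c(\delta)=\langle\xi,\varphi\delta\rangle=\langle\xi,\delta\varphi\rangle.
\]
As $\xi$ lowers both flags, it is a functional on $H^1$ of the complex $\calK_{12}$ whose edges strictly raise both indices. The first formula then shows that $c$ kills the deformations given by edges whose source has an index 3. The second shows that it kills those given by edges whose target has an index 1. Thus $c$ comes from a covector on the middle piece $M_{22}$, that is, from a map $\vartheta\colon M_{22}\to\tau M_{22}$.

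Set $A:=F_2\cap F'_2$ and $A':=F_1+F'_1$, so that $M_{22}$ is the image of $A$ in $M/A'$. Evaluating the first formula on $\Ext^1(M/A',A)$ shows that $\vartheta$ is induced by $\xi\varphi_2\colon A\to\tau(M/A')$. The covector $c$ vanishes on $\Ext^1(M/(F_2+F'_2),M)$, so the second formula shows that $\varphi_2\xi$ vanishes modulo $\tau(F_2+F'_2)$. Since $\xi(F_2+F'_2)\subset\tau A'$, we obtain $\vartheta^2=0$.

If $\vartheta\ne0$, then $\Ext^1(\ker\vartheta,M_{22}/\ker\vartheta)\neq0$ by~\eqref{E:Serre}. But our point is very general in $Z_w$, so $M_{22}$ is very general in $\Coh$. Generic smoothness of the stacks of subsheaves then gives $\Ext^1(U,M_{22}/U)=0$ for every subsheaf $U$. Hence $c=0$. So $\theta$ and $\theta'$ both vanish on the tangent space of $R$, which contradicts their independence.

Therefore $Z_w$ is a branch, and $\dim Z_w=\dim Y$. Counting edges by inclusion--exclusion gives $\chi(\calK_{12})=0$. Form $\calK_{12}$ for two independent points of $Z_w$. It is a quotient of the pullback of $\calK$ along either projection $Z_w\times Z_w\to Z\times Z$. Its $H^1$ is nonzero at our diagonal point, because of $\xi$. So its determinant cuts out a hypersurface germ contained in both pullbacks of $\{J=0\}$. These are smooth hypersurface germs by Proposition~\ref{P:simple}, so they coincide.
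\end{proof}

\section{Fibrations of Schubert problems}\label{S:fib}

Let $\LL$ be the Galois closure of $\CC(Z)/\CC(Y)$ and let $\tY$ be the normalization of $Y$ in $\LL$. We regard $\Omega$ as the set of rational maps $a\colon\tY\dashrightarrow Z$ over $Y$, or equivalently as a set of $\LL$-points of $Z$. For a divisor $H$ on $Z\times Z$, write $H(a,\cdot)$ and $H(\cdot,a)$ for its slices, which are divisors on $Z_\LL$.

Let $\Gamma\subset\tY$ be the preimage of a general complete intersection curve in $Y$. It avoids any given set of codimension two. A divisor that moves in a covering family has positive degree on $\Gamma$.

\subsection{Walls}
A \emph{wall} is an irreducible divisor $v\subset\tY$ that is ramified over $Y$. By Proposition~\ref{P:simple}, its inertia group is generated by an involution $\sigma_v$. Let $p\in v$ be very general and suppose that $\sigma_v$ moves $a$. Then $a$ is \'etale at $p$ and $a(p)$ is a ramified solution. Pull back $\{J=0\}$ along $a\times a$ to a germ at $(p,p)$. By Proposition~\ref{P:simple}, the germs obtained from $a$ and from $\sigma_va$ have different tangent spaces. By Proposition~\ref{P:pair}, every solution moved by $\sigma_v$ gives one of these two germs.

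From now on each wall is \emph{oriented} by a choice of one of its two germs. Let $\Omega_v$ be the set of solutions that give the chosen germ. The solutions moved by $\sigma_v$ then form the disjoint union $\Omega_v\sqcup\sigma_v\Omega_v$.

Let $a\in\Omega_v$. By Proposition~\ref{P:simple}, both partial differentials of $J$ are nonzero at $(a,\sigma_va)$ and at $(\sigma_va,a)$. A single prime passes through these points, and we call it the \emph{label} of $(a,v)$. Define
\begin{align*}
 x(a,v)&:=\text{the geometric component of $J(a,\cdot)$ through $\sigma_va$},\\
 y(a,v)&:=\text{the geometric component of $J(\cdot,a)$ through $\sigma_va$}.
\end{align*}
Each contains a smooth $\LL$-point of its slice, so each is defined over $\LL$.

Let $\calD_v\subset\tY\times\tY$ be the irreducible hypersurface with the chosen germ. Its generic fiber over the first factor has a smooth rational point given by $\sigma_v$, so it is geometrically irreducible. Let $\Lambda_v\subset\LL$ be the field of definition of this fiber over $\CC$. For every $a\in\Omega_v$, the fiber is a component of $a^{-1}(x(a,v))$ and maps onto $x(a,v)$. Therefore
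\begin{equation}\label{E:field}
\begin{gathered}
 x(a,v)\text{ is defined over }\Lambda_v,\text{ and}\\
 \Lambda_v\text{ is algebraic over the field of definition of }J(a,\cdot).
\end{gathered}
\end{equation}
Note that $\Lambda_v$ does not depend on $a\in\Omega_v$. The same statements hold for $y$, using the second factor.

\begin{lemma}\label{L:label}
Let $H$ be a prime and $a\in\Omega$. Then $H$ is the label of $(a,v)$ for some wall $v$. For any such $v$, the geometric components of $H(a,\cdot)$ and $H(\cdot,a)$ are the $x(a,gv)$ and the $y(a,gv)$, where $g\in G$ fixes $a$.
\end{lemma}

\begin{proof}
As $Z$ is rational, $\mathcal O(H)$ is the exterior product of the classes of the two slices of $H$, and both of these move. Hence the equation of $H$, evaluated at $(a,a)$, has a zero on $\Gamma$. This is a zero of the Jacobian, so it lies on a wall, which has label $H$. The geometric components of $H(a,\cdot)$ are conjugate over $a^*\CC(Z)$, and one of them is $x(a,v)$, which is defined over $\LL$. The same applies to $y$.
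\end{proof}

\begin{proposition}\label{P:separate}
Let $\Sigma$ be a $G$-stable set of walls. Let $a\neq b$ be solutions such that $a\in\Omega_v\Leftrightarrow b\in\Omega_v$ for all $v\in\Sigma$. Then $(a,b)$ lies on a prime that does not occur as a label for any wall in $\Sigma$.
\end{proposition}

\begin{proof}
Factor $J=J_\Sigma J'$, where $J_\Sigma$ collects the primes that do occur as such labels. Let $Z_w$ be the variety of pairs with the relative position of $(a,b)$. It is irreducible and generically finite over $Y$, so its generic point is $(a,b)$. Write $a,b\colon Z_w\to Z$ for the projections, and let $z\in Z_w$ be general.

The lowest-order term of $J_\Sigma(a(z'),b(z''))$ along the diagonal $z'=z''$ is a nonzero homogeneous polynomial $h$ on the normal space $T_zZ_w$. Up to sign, $h$ is the lowest-order term at $z$ in either variable when the other is fixed at $z$.

By Lemma~\ref{L:label} and~\eqref{E:field}, the divisor $J_\Sigma(a,\cdot)$ is defined over the algebraic closure of the field of $J(a,\cdot)$, and also over that of $J(b,\cdot)$. So it is constant along the fibers of both maps $Z_w\to\Zs$. Thus $h$ is invariant under translation by the deformations given by edges whose source has an index 3. Similarly, $J_\Sigma(\cdot,b)$ is constant along the fibers of both maps to $\Zq$, so $h$ is invariant under those whose target has an index 1. Hence $h$ is pulled back from $\Ext^1(M_{22},M_{22})$.

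Write $F_\bullet$ and $F'_\bullet$ for the two flags, and consider the arrow
\begin{equation}\label{E:arrow}
 F_1/(F_1\cap F'_1)\ \longrightarrow\ F_2/(F_2\cap F'_2).
\end{equation}
Its terms are not both zero, since $a\neq b$. It is a quotient of $F_1\to F_2$ and a subobject of $M/F'_1\to M/F'_2$. To give this arrow is to give an extension of $M_{13}$ by $M_{12}$ and an extension of $M_{23}$ by $M_{13}$. The map on $Z_w$ that records both~\eqref{E:arrow} and $M_{22}$ is smooth, since it induces a quotient map of deformation complexes. So there is a smooth germ $S\subset Z_w$ through $z$ on which~\eqref{E:arrow} is constant, and whose tangent space maps onto $\Ext^1(M_{22},M_{22})$.

For $z''\in S$, an isomorphism between the two arrows gives a nonzero element of $H^0(\calK(a(z),b(z'')))$. Thus $J(a(z),b(\cdot))$ vanishes on $S$. The factor $J_\Sigma$ does not vanish identically on $S$, as $h$ is nonzero on $T_zS$. So $J'$ does, and $J'(a,b)=0$. A divisor pulled back from a factor cannot contain $(a,b)$, and the proposition follows.
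\end{proof}

\subsection{Roots and levels}
For $a,b\in\Omega$ with flags $F_\bullet,F'_\bullet$, set
\[
 d(a,b):=\sum_{i,j}\ell(F_i\cap F'_j),\qquad \ell:=\deg+c\cdot\operatorname{rank}.
\]
This function is symmetric and $G$-invariant. When two flags specialize, the flat limit of $F_i\cap F'_j$ is a subsheaf of the intersection of the limits. Only finitely many classes of quotients arise in this way at the walls, and we take $c$ so large that $\ell$ is positive on the nonzero ones. Proposition~\ref{P:pair} then gives
\begin{equation}\label{E:half}
 d(a,b)>d(a,\sigma_vb)\qquad\text{for all }a,b\in\Omega_v.
\end{equation}

View $d$ as a self-adjoint operator on the Euclidean space with orthonormal basis $\Omega$. It commutes with $G$. The $(-1)$-eigenspace of $\sigma_v$ has the basis $a-\sigma_va$ for $a\in\Omega_v$. By~\eqref{E:half}, the matrix of $d$ in this basis has positive entries. By the Perron--Frobenius theorem, its largest eigenvalue is simple and has a unit eigenvector $\alpha_v$ with positive coordinates. Call $\alpha_v$ the \emph{root} of $v$. Then
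\[
 \Omega_v=\{a\in\Omega\mid\langle a,\alpha_v\rangle>0\}.
\]
Let $\mu_1<\dotsb<\mu_r$ be the numbers that occur as these largest eigenvalues. A wall has \emph{level} $j$ if its eigenvalue is $\mu_j$. Let $L_j$ be the span of the roots of level $j$. It is $G$-stable and lies in the $\mu_j$-eigenspace of $d$.

If $v$ has level $j$, then $\sigma_v$ acts on $L_j$ as the reflection in $\alpha_v$, and it acts trivially on $L_i$ for $i>j$. The walls of level $j$ thus generate a finite real reflection group $W_j$ on $L_j$. Every reflection in $W_j$ is conjugate to a generator, so it comes from a wall.

Let $\Omega_j$ be the image of $\Omega$ under orthogonal projection to $L_j\oplus\dotsb\oplus L_r$. Let $U_j\subset G$ be generated by the $\sigma_v$ of level at most $j$.

\begin{proposition}\label{P:tower}
All walls with a given label have the same level. For $0\le j\le r$, the fibers of $\Omega\to\Omega_{j+1}$ are the orbits of $U_j$. In particular, $\Omega=\Omega_1$, and the fibers of $\Omega_j\to\Omega_{j+1}$ are the orbits of $W_j$.
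\end{proposition}

\begin{proof}
Let $\Sigma$ consist of the walls of level greater than $j$. Proposition~\ref{P:separate} applies to any two distinct solutions with the same image in $\Omega_{j+1}$. Applying it to $a$ and $\sigma_va$, where $v$ has level $j$, shows that the label of $(a,v)$ occurs at no greater level. This proves the first assertion, and so each prime has a level.

Write the equation of the union of the primes of level at most $j$ as $\langle\kappa(z),\kappa'(z')\rangle$. Here $\kappa$ and $\kappa'$ are sections of line bundles on $Z$ with values in a finite-dimensional vector space and in its dual. For $a\in\Omega$, set
\[
 \varepsilon_a:=\frac{\kappa(a)\otimes\kappa'(a)}{\langle\kappa(a),\kappa'(a)\rangle}.
\]
This is an idempotent matrix of rank one with entries in $\LL$. By Proposition~\ref{P:separate}, $\varepsilon_a\varepsilon_b=0$ when $a\neq b$ have the same image in $\Omega_{j+1}$.

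For an orbit $O$ of $U_j$, set $\varepsilon_O:=\sum_{a\in O}\varepsilon_a$. Its poles on $\tY$ are at most simple and lie on walls of level at most $j$. It is invariant under the inertia involution of each such wall, so its entries have even order there. Hence $\varepsilon_O$ has no poles and is a constant matrix. As $G$ permutes the orbits of $U_j$ transitively, $\varepsilon_O$ does not depend on $O$. If two orbits had the same image in $\Omega_{j+1}$, this nonzero idempotent would have square zero.
\end{proof}

\section{The layers are products of symmetric groups}\label{S:sym}

\subsection{Constraints on the roots}

\begin{lemma}\label{L:rigid}
Let $\rho=\sigma_u$ move $a$, and suppose that $a,\rho a\in\Omega_v$. Then one of the following holds.
\begin{enumerate}
\item $\rho$ fixes $x(a,v)$, and $y(\rho a,v)=y(a,v)$.
\item $\rho$ fixes $y(a,v)$, and $x(\rho a,v)=x(a,v)$.
\end{enumerate}
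In either case, $x(a,v)$ equals $x(\rho a,v)$ or $x(\rho a,\rho v)$, and likewise for $y$.
\end{lemma}

\begin{proof}
By Proposition~\ref{P:simple}, the divisor $a(u)$ dominates $\Zs$ or $\Zq$. Suppose the former. Then the valuation of $u$ is trivial on the field of definition of $J(a,\cdot)$, and hence on the algebraic closure of that field in $\LL$. As $a$ lies in both $\Omega_v$ and $\Omega_{\rho v}$, this closure contains $\Lambda_v$ and $\Lambda_{\rho v}=\rho\Lambda_v$ by~\eqref{E:field}. For $f\in\Lambda_v$, the element $f-\rho f$ vanishes on $u$, so it is zero.

Thus $\rho$ fixes $\Lambda_v$ pointwise. It therefore fixes $x(a,v)$, and $(\rho\times1)\calD_v=\calD_v$. The generic fiber of $\calD_v$ over the second factor is then $\rho$-stable, so its images $y(a,v)$ and $y(\rho a,v)$ agree. The other case is symmetric.
\end{proof}

Fix $j$ and let $J_j$ be the union of the primes of level $j$. If $u$ has level less than $j$ and $v$ has level $j$, then $\sigma_u$ preserves $\Omega_v$. By Lemmas~\ref{L:label} and~\ref{L:rigid} and Proposition~\ref{P:tower}, the slices $J_j(a,\cdot)$ and $J_j(\cdot,a)$ depend only on the image of $a$ in $\Omega_j$. Let $\overline Z\to Y$ be the finite normal cover corresponding to $\Omega_j$. It follows that $J_j$ is the preimage of a divisor $\overline J$ on $\overline Z\times\overline Z$, away from divisors pulled back from a factor.

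For the rest of this section, $a$ denotes an element of $\Omega_j$ and all roots have level $j$. Call a root $\alpha$ \emph{positive} if $\langle a,\alpha\rangle>0$. A wall $v$ with root $\alpha$ acts on $\Omega_j$ by the reflection $s_\alpha$. For positive $\alpha$ and any lift $\tilde a\in\Omega$ of $a$, the image of $x(\tilde a,v)$ in $\overline Z$ is the unique component of $\overline J(a,\cdot)$ through $s_\alpha a$. It depends only on $(a,\alpha)$, and we denote it by $x(a,\alpha)$ or $x(\alpha)$. Define $y(\alpha)$ in the same way. The \emph{label} of $\alpha$ is the component of $\overline J$ through $(a,s_\alpha a)$.

Let $S_x(\alpha)$ and $S_y(\alpha)$ be the stabilizers of $x(\alpha)$ and $y(\alpha)$ in $W_j$. Let $W_\alpha$ be generated by the reflections in $W_j$ that fix $\alpha$.

\begin{lemma}\label{L:rules}
Let $\alpha$ and $\beta$ be positive roots.
\begin{enumerate}
\item[(a)] Both $S_x(\alpha)$ and $S_y(\alpha)$ contain $W_\alpha$. Neither contains $s_\alpha$.
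\item[(b)] A reflection $\rho$ with $\rho a\neq a$ and $\langle\rho a,\alpha\rangle>0$ lies in $S_x(\alpha)$ or in $S_y(\alpha)$.
\item[(c)] If $x(\alpha)=x(\beta)$ or $y(\alpha)=y(\beta)$, then $\alpha$ and $\beta$ make an angle of at most $60^\circ$.
\item[(d)] If $\alpha$ and $\beta$ have the same label, then some positive root $\gamma$ has $x(\gamma)=x(\alpha)$ and $y(\gamma)=y(\beta)$.
\item[(e)] If a reflection fixes $a$ and moves $\alpha$, then some positive root $\gamma\neq\alpha$ has $x(\gamma)=x(\alpha)$ or $y(\gamma)=y(\alpha)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (b) follows from Lemma~\ref{L:rigid}. If a reflection $\rho$ fixes $\alpha$, then $\rho\, x(a,\alpha)=x(\rho a,\alpha)$. This equals $x(a,\alpha)$, trivially if $\rho a=a$ and by Lemma~\ref{L:rigid} otherwise. The divisor $x(\alpha)$ contains $s_\alpha a$, but it does not contain $a$ because the Jacobian is nonzero. The same holds for $y$, which proves (a).

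For (c), suppose that $x(\alpha)=x(\beta)$, so this divisor contains $s_\beta a$. If $\langle s_\beta a,\alpha\rangle>0$, then Lemma~\ref{L:rigid} makes it a component of $\overline J(s_\beta a,\cdot)$, which does not contain $s_\beta a$. Hence $\langle a,\alpha\rangle\leq2\langle\alpha,\beta\rangle\langle a,\beta\rangle$. Combining this with the symmetric inequality gives $2\langle\alpha,\beta\rangle\geq1$. The argument for $y$ is the same.

For (d), let $\overline H$ be the common label. Let $Z_x$ and $Z_y$ be the finite normal covers of $\overline Z$ that parametrize a point together with a geometric component of the first or the second slice of $\overline H$. Then $\overline H$ lifts birationally to a divisor $\Theta\subset Z_x\times Z_y$ that dominates both factors. By Lemma~\ref{L:primes}, both factors are unirational. So on their smooth loci $\mathcal O(\Theta)$ is an exterior product of two moving classes.

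The pairs $(a,x(\alpha))$ and $(a,y(\beta))$ give finite maps from $\tY$ to $Z_x$ and $Z_y$. The pullback of $\Theta$ to $\tY\times\tY$ has positive degree on the diagonal copy of $\Gamma$, so it contains a point $(p,p)$ with $p\in\Gamma$. Near that point it lies in the pullback of $J_j$ along $\tilde a\times\tilde a$. Hence $p$ lies on a wall $v$ of level $j$, which we orient so that $\tilde a\in\Omega_v$, and near $(p,p)$ the pullback of $\Theta$ is the smooth germ $\calD_v$. This germ contains the graph of $\sigma_v$. Therefore $\sigma_va$ lies on both $x(\alpha)$ and $y(\beta)$, and we may take $\gamma=\alpha_v$.

For (e), the root $\alpha$ and its reflected image $\beta$ are positive and have the same label. Take $\gamma$ from (d). If $\gamma=\alpha$, then $y(\beta)=y(\alpha)$ and we use $\beta$ instead.
\end{proof}

\begin{proposition}\label{P:typeA}
Every irreducible factor of $W_j$ has type $A$.
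\end{proposition}

\begin{proof}
Suppose that a factor $W$ has another type. Choose $a\in\Omega_j$ that is not fixed by $W$, and choose simple roots $\beta$ of $W$ with $\langle a,\beta\rangle\geq0$. We use the classification of finite reflection groups~\cite{Hu}. In this proof, roots and the subgroups $W_\alpha$ are taken in $W$.

\smallskip\noindent\emph{Rank at least three.}
For every root $\alpha$, the roots orthogonal to $\alpha$ span $\alpha^\perp$. Moreover,
\begin{equation}\label{E:generate}
 s_\alpha\in\langle W_\alpha,s_\delta\rangle\quad\text{for every root $\delta$ that is not orthogonal to $\alpha$.}
\end{equation}
In the crystallographic cases, rescale the roots so that $\alpha$ is long. We may assume that $\langle\delta,\alpha^\vee\rangle=1$. Outside type $A$, the roots of a given length with this property form one $W_\alpha$-orbit, so the group contains $s_{\alpha-\delta}$. If $\delta$ is long, then $s_\alpha=s_\delta s_{\alpha-\delta}s_\delta$. If $\delta$ is short, then $s_\delta s_{\alpha-\delta}\in s_\alpha W_\alpha$. In types $H_3$ and $H_4$, the only reflection subgroups that strictly contain $W_\alpha$ are $W_\alpha\times\langle s_\alpha\rangle$ and $W$. This gives~\eqref{E:generate}.

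Take a simple root $\alpha$ with $\langle a,\alpha\rangle>0$, and let $\rho$ be the reflection in an adjacent simple root. Then $\langle\rho a,\alpha\rangle>0$. If $\rho a\neq a$, then Lemma~\ref{L:rules}(b) puts $\rho$ in one of the two stabilizers of $\alpha$. If $\rho a=a$, then by (e) and (a) one of them contains $W_\gamma$ for some $\gamma\ne\pm\alpha$. In both cases a stabilizer contains $W_\alpha$ and a reflection that moves $\alpha$. By~\eqref{E:generate}, this contradicts (a).

\smallskip\noindent\emph{Type $I_2(m)$ with $m\geq4$, and $a$ fixed by a reflection.}
The positive roots make angles $k\pi/m$, for $0<k<m$, with the root of that reflection. It exchanges the roots with $k=1$ and $k=m-1$, so these have the same label. The angle between them exceeds $60^\circ$, so by (c) they differ in both $x$ and $y$. By (d) and (c), two distinct roots lie within $60^\circ$ of both. Such a root has $2m/3-1\leq k\leq m/3+1$, but this interval has length less than one.

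\smallskip\noindent\emph{Type $I_2(m)$ with $m\geq4$, and $a$ fixed by no reflection.}
List the positive roots $\alpha_1,\dotsc,\alpha_m$ in angular order, and index their reflections $s_i$ modulo $m$. Among these roots, $s_1$ makes only $\alpha_1$ negative, $s_0$ makes only $\alpha_m$ negative, and $s_{-1}$ makes only the last three negative.

Take $\alpha=\alpha_3$ if $m\geq6$ and $\alpha=\alpha_2$ if $m=5$. By (b), two of $s_1,s_0,s_{-1}$ lie in the same stabilizer of $\alpha$. Any two of them generate a group containing $s_\alpha$, contradicting (a). If $m=4$, take $\alpha=\alpha_2$. Then $s_0\in W_\alpha$ lies in both stabilizers and $s_1$ lies in one, which must contain $W$. This also contradicts (a).
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Let $\widehat G\supset G$ be the group of automorphisms of $\LL$ that preserve $\CC$ and fix $\QQ(Y)$ pointwise. The permutation group that it induces on $\Omega$ is the Galois group over $\QQ$. Since $Z$ and $J$ are defined over $\QQ$ and relative positions are preserved, $\widehat G$ permutes the walls and commutes with $d$. It therefore permutes the roots of each level and acts on each $\Omega_j$. So $\overline Z$ is defined over $\QQ$, and the constructions of $x$ and $y$ are $\widehat G$-equivariant. By Lemma~\ref{L:primes}, $\widehat G$ fixes each label.

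We claim that any $g\in\widehat G$ that acts trivially on $\Omega_{j+1}$ acts on $\Omega_j$ as an element of $W_j$. Let $\Phi$ be an irreducible component of the root system of $W_j$, and choose $a\in\Omega_j$ with a positive root $\alpha\in\Phi$. It suffices to show that $g$ preserves $\Phi$ and acts on it through its reflection group. By Proposition~\ref{P:tower}, we may multiply $g$ by an element of $W_j$ so that $ga=a$. Then $g\alpha$ and $\alpha$ are positive roots with the same label. By Lemma~\ref{L:rules}(d) and (c), some root is orthogonal to neither of them. Hence $g\Phi=\Phi$.

By Proposition~\ref{P:typeA}, we may identify $\Phi$, up to scale, with $\{e_i-e_k\mid i\neq k\}\subset\RR^m$. Order the coordinates so that the projection $\lambda\neq0$ of $a$ satisfies $\lambda_1\geq\dotsb\geq\lambda_m$. Multiplying $g$ by an element of $S_m$ that fixes $\lambda$, we may assume that it preserves this chamber. If $g$ now acts nontrivially on $\Phi$, then $m\geq3$ and $g$ acts by $e_i\mapsto-e_{m+1-i}$. In particular, $\lambda_i=-\lambda_{m+1-i}$.

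Suppose that this happens, and take $\alpha=e_1-e_m$. As $g$ fixes $a$ and $\alpha$, it normalizes $S_x(\alpha)$ and $S_y(\alpha)$. One of these stabilizers contains a transposition $(1\ l)$ or $(l\ m)$ with $1<l<m$. Indeed, if $\lambda_1>\lambda_2$, then $\lambda_2>\lambda_m$, and Lemma~\ref{L:rules}(b) applies to $(1\ 2)$. If $\lambda_1=\lambda_2$, then $m\geq4$. By (e), (c), and (a), a stabilizer then contains $W_\gamma$ for a root $\gamma=e_1-e_k$ or $e_k-e_m$ with $1<k<m$, and $W_\gamma$ contains such a transposition.

After conjugating by $g$, that stabilizer contains transpositions of both kinds. It also contains $W_\alpha$, and so it contains $s_\alpha=(1\ m)$. This contradicts Lemma~\ref{L:rules}(a) and proves the claim.

Conversely, $W_j$ is induced by $U_j\subset G$. So for both $G$ and $\widehat G$, the $j$th kernel in the tower is $W_j$. By descending induction on $j$, they induce the same group on $\Omega=\Omega_1$. By Proposition~\ref{P:typeA}, $W_j$ is a product of symmetric groups. By Proposition~\ref{P:tower}, each fiber of $\Omega_j\to\Omega_{j+1}$ is a $W_j$-orbit in the sum of their reflection representations. An orbit of $S_m$ in $\RR^m$ is a set of ordered partitions of $[m]$ with prescribed part sizes, which completes the proof.
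\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:main}]
The statement on composition factors follows from Theorem~\ref{T:main}(1). Suppose that $G$ is primitive and $|\Omega|>1$. Then $\Omega$ maps bijectively to the last set in the tower that has more than one element. So $\Omega$ is a product of sets of ordered partitions, acted on by the corresponding product of symmetric groups. Primitivity allows only one nontrivial factor. Its partitions have two parts, since otherwise merging two parts would give a proper quotient. Thus $G$ is $S_m$ acting on $k$-subsets. This action preserves the size of the intersection of two subsets, so it is 2-transitive only when $k=1$ or $k=m-1$.
\end{proof}

\section{Conclusion}

Every Schubert Galois group in a two-step flag manifold is assembled from full symmetric groups, as the fibrations found in $\Gr(4,9)$ suggested. This determines the possible composition factors and the primitive groups, and it shows that the ground field plays no role. We have not determined which towers occur, nor how to read the tower from the Schubert conditions. The argument does not cover flags with three or more steps. The restriction to two steps is used in Propositions~\ref{P:simple}, \ref{P:pair}, and~\ref{P:separate}, and whether Theorem~\ref{T:main} holds for longer flags remains open.

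\begin{thebibliography}{99}

\bibitem{Be} P.~Belkale, \emph{Invariant theory of $GL(n)$ and intersection theory of Grassmannians}, Int. Math. Res. Not. (2004), no.~69, 3709--3721.

\bibitem{Bo} T.~Bozec, \emph{Irreducible components of the global nilpotent cone}, {\tt arXiv:1712.07362}.

\bibitem{BdCS} C.~J. Brooks, A.~Mart\'in del Campo, and F.~Sottile, \emph{Galois groups of Schubert problems of lines are at least alternating}, Trans. Amer. Math. Soc. \textbf{367} (2015), 4183--4206.

\bibitem{BKT} A.~S. Buch, A.~Kresch, and H.~Tamvakis, \emph{Gromov--Witten invariants on Grassmannians}, J. Amer. Math. Soc. \textbf{16} (2003), 901--915.

\bibitem{DSW} H.~Derksen, A.~Schofield, and J.~Weyman, \emph{On the number of subrepresentations of a general quiver representation}, J. Lond. Math. Soc. (2) \textbf{76} (2007), 135--147.

\bibitem{GHS} O.~Garc\'ia-Prada, J.~Heinloth, and A.~Schmitt, \emph{On the motives of moduli of chains and Higgs bundles}, J. Eur. Math. Soc. \textbf{16} (2014), 2617--2668.

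\bibitem{GL} W.~Geigle and H.~Lenzing, \emph{A class of weighted projective curves arising in representation theory of finite-dimensional algebras}, Lecture Notes in Math., vol.~1273, Springer, 1987, pp.~265--297.

\bibitem{Ha} J.~Harris, \emph{Galois groups of enumerative problems}, Duke Math. J. \textbf{46} (1979), 685--724.

\bibitem{Hu} J.~E. Humphreys, \emph{Reflection groups and Coxeter groups}, Cambridge University Press, 1990.

\bibitem{J} C.~Jordan, \emph{Trait\'e des substitutions et des \'equations alg\'ebriques}, Gauthier-Villars, Paris, 1870.

\bibitem{La} G.~Laumon, \emph{Un analogue global du c\^one nilpotent}, Duke Math. J. \textbf{57} (1988), 647--671.

\bibitem{LR} S.~Liao and L.~Rybnikov, \emph{Maximal transitivity of the cactus group on standard Young tableaux}, {\tt arXiv:2506.16561}.

\bibitem{MSW} A.~Mart\'in del Campo, F.~Sottile, and R.~L. Williams, \emph{Classification of Schubert Galois groups in $\Gr(4,9)$}, {\tt arXiv:1902.06809}.

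\bibitem{RSSS} J.~Ruffo, Y.~Sivan, E.~Soprunova, and F.~Sottile, \emph{Experimentation and conjectures in the real Schubert calculus for flag manifolds}, {\tt arXiv:math/0507377}.

\bibitem{SW} F.~Sottile and J.~White, \emph{Double transitivity of Galois groups in Schubert calculus of Grassmannians}, Algebr. Geom. \textbf{2} (2015), 422--445.

\bibitem{SWY} F.~Sottile, R.~Williams, and L.~Ying, \emph{Galois groups of composed Schubert problems}, Facets of algebraic geometry, Vol.~II, Cambridge University Press, 2022, pp.~336--366.

\bibitem{SY} F.~Sottile and T.~Yahl, \emph{Galois groups in enumerative geometry and applications}, {\tt arXiv:2108.07905}.

\bibitem{Va} R.~Vakil, \emph{Schubert induction}, Ann. of Math. (2) \textbf{164} (2006), 489--512.

\end{thebibliography}

\end{document}
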